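# Optimal Multiplication with Shifts and Masks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We multiply two $w$-bit words using $O(\log w)$ additions, shifts and Boolean operations, and $O(1)$ precomputed words. This closes the gap between the $\Omega(\log w)$ lower bound and the $(\log w)^{1+o(1)}$ algorithm of Brodnik, Miltersen and Munro. Our method also applies to carry-less products. On a multitape Turing machine it multiplies polynomials of degree less than $n$ over $\mathbb F_q$ in time $O(n\log q\,\log(n\log q))$. Harvey and van der Hoeven obtained this bound under an unproved hypothesis on primes, and we need no hypothesis.

The technical contribution is a Fourier transform that runs inside a word like a Benes network. It has logarithmically many mask-shift-add stages, and only a few rounds of pointwise multiplication.

## 1 Introduction

Fusion trees, universal hashing and many other word RAM techniques depend on multiplication. It is natural to ask what this instruction costs on a machine that can only add, shift and perform Boolean operations, the *practical RAM* of Miltersen [18]. We measure the number of operations, and also the number of precomputed words, or *constants*. We consider both the integer product and the *carry-less* product, in which a word is read as a polynomial over $\mathbb F_2$.

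The schoolbook method takes $O(w)$ operations on $w$-bit words. Brodnik, Miltersen and Munro [6] reduced this to $(\log w)^{1+o(1)}$ and proved that $\Omega(\log w)$ operations are necessary.

A word operation can be built from $O(w)$ gates. Hence a straight-line program that meets the lower bound yields multiplication circuits of size $O(w\log w)$. Such circuits were first found by Harvey and van der Hoeven [13]. They do not translate directly into a short program, because they rotate different parts of the data by different distances, whereas a shift moves all bits alike. A recent preprint [19] multiplies $n$-bit integers in time $O(n(\log n)^{1-\kappa})$, $\kappa=2^{-182}$, on a Turing machine. By the lower bound, that saving has no counterpart within a word.

For carry-less products, even circuits of size $O(w\log w)$ were, to our knowledge, available only conditionally. Packing a binary polynomial into an integer costs a logarithmic factor, so the integer results do not supply them. For degree $n$ and a fixed finite field, the main bounds on bit complexity are as follows.

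1. The methods of Schönhage and Strassen give $O(n\log n\log\log n)$; see [7].
2. Harvey, van der Hoeven and Lecerf [15] obtain $O(n\log n\,8^{\log^*n})$, and the constant 8 is lowered to 4 in [12]. This is the best unconditional bound that we are aware of.
3. Harvey and van der Hoeven [14] obtain $O(n\log n)$, assuming a hypothesis on the least prime in an arithmetic progression.

| Product | Model | Ref. | Cost | Hypothesis |
|---|---|---|---|---|
| Integers | practical RAM | [6] | $(\log w)^{1+o(1)}$ | none |
| Integers, carry-less | practical RAM | This paper | $\Theta(\log w)$, with $O(1)$ constants | none |
| Fixed $\mathbb F_q[x]$ | Turing machine | [12] | $O(n\log n\,4^{\log^*n})$ | none |
| $\mathbb F_q[x]$ | Turing machine | [14] | $O(n\log q\log(n\log q))$ | least primes |
| $\mathbb F_q[x]$ | Turing machine | This paper | $O(n\log q\log(n\log q))$ | none |

*Table 1. The cost of multiplication. The word length is $w$ and the degree is less than $n$.*

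Our starting point is the bit selector of Cohen, Fiat, Hershcovitch and Kaplan [8]. It cuts a word into blocks and routes them through a Benes network, at $O(1)$ operations per stage. The control bits of all stages are packed into $O(1)$ words and expanded into masks when needed.

Consider running a fast Fourier transform on the blocks in the same way. Its additions fit this scheme. However, each of its $\Theta(\log w)$ levels also multiplies the blocks by roots of unity, and that is too expensive. We therefore seek a network with $O(\log w)$ additive stages and far fewer multiplicative ones. Our main contribution is a network with only $(\log\log w)^{O(1)}$ of the latter.

## 2 High level overview of the results and their implications

**Computation model:** A *program* on $\ell$-bit registers is a straight-line sequence of unit cost steps. A step adds or subtracts modulo $2^\ell$, applies a bitwise Boolean operation, shifts by a fixed distance, or loads a constant. The program and its constants depend only on the word length. Logarithms are binary, and $[m]=\{0,\dots,m-1\}$.

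**Theorem 1.** *The integer product and the carry-less product of two $w$-bit words can each be computed by a program on $w$-bit registers with $O(\log w)$ steps and $O(1)$ constants. Any program for either product has $\Omega(\log w)$ steps.*

**Theorem 2.** *Let $\mathbb F_q$ be given by a prime $p$ and an irreducible polynomial over $\mathbb F_p$. A deterministic multitape Turing machine multiplies two polynomials of degree less than $n$ over $\mathbb F_q$ in time $O(n\log q\,\log(n\log q))$, uniformly in $n$ and $q$.*

**Removing multiplication:** A word RAM algorithm that makes $T$ steps, of which $T'$ are multiplications, runs on the practical RAM in time $O(T+T'\log w)$.

**Circuits:** Binary polynomials of degree $n$ have multiplication circuits of size $O(n\log n)$. We also get such circuits for integers, using exact arithmetic in place of the Gaussian resampling of [13].

### 2.1 Introducing Fourier networks

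A transform whose length is a product of distinct small primes is a tensor product of short transforms (Good [10]). If the short transforms are run in lockstep, their pointwise multiplications merge. This is the principle of Winograd's nested algorithm [22] and of the vector-radix transform [11].

The obstacle is space. The usual fast algorithm for a short transform pads its input by a constant factor, and over $d$ axes the padding compounds to $2^{\Theta(d)}$. We show that *two copies* of a short transform can be computed in logarithmic depth with no padding. The index bit that distinguishes the copies is borrowed from axes that are idle at the time.

The ingredients have a history. We use Bluestein's identity [5] and Whitehead's factorization into three shears. Geiger et al. [9] applied the latter to pairs of transforms, and computing with occupied registers goes back to Ben-Or and Cleve [3]. The use of many coprime axes for multiplication follows [13, 14], and our choice of finite field follows [15]. As we recall it, a companion preprint to [19], on exact complex transforms, also runs in-place factorizations of short transforms in lockstep. We claim no priority for that idea. What we need beyond it is the logarithmic depth of Lemma 5, with a single shift distance per stage.

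### 2.2 Word-level tools

The first lemma is folklore; see [16].

**Lemma 1.** *Consider a program with $T$ steps on $\ell$-bit registers.*

*(a) It can be run on $\ell'$-bit registers in $O(\lceil\ell/\ell'\rceil T)$ steps. If $\ell=O(\ell')$, then $c$ constants become $O(c+1)$ constants.*

*(b) On registers divided into $\ell$-bit fields, it can be run in all fields at once in $O(T)$ steps. Every constant used is one $\ell$-bit pattern, repeated in all fields.*

*Proof.* Part (a) is multiword arithmetic. For (b), follow each shift by a mask that clears the bits which changed fields. If $H$ marks the top bit of every field, the fieldwise sum is
$$\big((x\wedge\neg H)+(y\wedge\neg H)\big)\ \mathrm{XOR}\ \big((x\ \mathrm{XOR}\ y)\wedge H\big).$$
For subtraction use $x-y=\neg(\neg x+y)$. ∎

Divide a register into $m$ blocks of $\beta$ bits. A *block mask* is a constant in which every block is all zeros or all ones. The next lemma is the block permutation of [8], given there for $\beta=\log w$. Part (a) for single bits appears in [6].

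**Lemma 2.** *(a) Any fixed permutation of the blocks takes $O(\log m)$ steps, using only block masks. (b) Any $\beta$ block masks can be stored in one register so that, with one more constant, each is recovered in $O(1)$ steps.*

*Proof.* (a) Round $m$ up to a power of two. A Benes network realizes the permutation in $2\log m-1$ stages. Each stage exchanges some pairs of blocks that lie a common distance apart, which takes three masks and two shifts.

(b) Store mask $j$ in bit $j$ of the blocks of a register $C$. Let $Z$ mark the lowest bit of every block, and put $y=(C\gg j)\wedge Z$. The mask is $(y\ll\beta)-y$. ∎

A mask followed by a permutation moves chosen blocks to chosen places and clears the rest. We call this a *selection*.

## 3 Fourier Networks

Let $\mathbb F$ be a field and let $N$ be a product of distinct primes, each at most $S$. We call $(\mathbb F,N,S)$ *admissible* if:

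- $\log S\le\sqrt{\log N}$;
- $\mathbb F$ contains a primitive $N$th root of unity $\zeta$;
- for some $\rho\in\{2,3\}$, it also contains a primitive root of unity whose order is the largest power of $\rho$ not exceeding $S$.

Throughout this section the triple is admissible and $N$ is sufficiently large.

**Definition 1.** A *stage* on vectors indexed by $[m]$ is a map
$$x_j\leftarrow x_j+c_j\,x_{j+\delta}\qquad(j\in J),$$
where $J$ and $J+\delta$ are disjoint subsets of $[m]$. The other entries are unchanged. The stage is *plain* if every $c_j$ is 1. The *depth* of an invertible matrix is the least number of stages in a factorization of it into stages and invertible diagonal matrices.

Depth is subadditive under products and direct sums, and is unchanged by inversion and transposition. If $B$ is a stage, then so is $I\otimes B\otimes I$, and the latter is plain when $B$ is.

**Lemma 3.** *Let $A_1,\dots,A_d$ have depths $L_1,\dots,L_d$, and let $L=\max_iL_i$. Then $I\otimes A_1\otimes\cdots\otimes A_d$ is a product of $\sum_iL_i$ plain stages and $L+1$ matrices of the form $I\otimes D_1\otimes\cdots\otimes D_d$, with every $D_i$ diagonal.*

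*Proof.* In a stage, remove from $J$ the indices with $c_j=0$. The stage then equals $DBD^{-1}$, where $B$ is plain and $D$ is diagonal with entry $c_j$ for $j\in J$ and 1 elsewhere. Merging adjacent diagonals gives
$$A_i=D_{i,L}B_{i,L}\cdots D_{i,1}B_{i,1}D_{i,0},$$
where $L_i$ of the $B_{i,l}$ are plain stages and the rest are identities. Take tensor products factor by factor. Each $I\otimes B_{1,l}\otimes\cdots\otimes B_{d,l}$ is the product over $i$ of the matrices $I\otimes B_{i,l}\otimes I$. ∎

For an $s\times s$ matrix $X$, define the shear
$$U(X)=\begin{pmatrix}I&X\\0&I\end{pmatrix}.$$
If the nonzero entries of $X$ lie on a single diagonal, not necessarily the main one, then $U(X)$ is a stage. For invertible $G$ and $H$ we have
$$U(X+Y)=U(X)U(Y),\qquad U(GXH)=(G\oplus H^{-1})\,U(X)\,(G\oplus H^{-1})^{-1}.\tag{1}$$

**Lemma 4.** *Let $2\le s\le S$ and $X=DTD'$, where $T$ is an $s\times s$ Toeplitz matrix and $D,D'$ are diagonal. Then $U(X)$ has depth $O(\log s)$.*

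*Proof.* Let $t$ be the largest power of $\rho$ not exceeding $s$. Let $\Phi$ be the Fourier transform of length $t$, with its outputs in digit-reversed order. The Cooley–Tukey algorithm writes $\Phi$ as a product of diagonals and $\log_\rho t$ matrices $I\otimes F_\rho\otimes I$, where $F_\rho$ is the transform of length $\rho$. By Gaussian elimination $F_\rho$ has depth $O(1)$, so $\Phi$ has depth $O(\log s)$. Every $t\times t$ circulant matrix has the form $\Phi^{-1}\Lambda\Phi$ with $\Lambda$ diagonal.

Partition $[s]$ into at most $2\rho$ intervals of length at most $\lceil t/2\rceil$. Fix two of them, $Z$ and $Z'$, and extend them to intervals $V,V'\subseteq[s]$ of length $t$. On $Z\times Z'$, the difference between the row and column index takes at most $t$ consecutive values. These are distinct modulo $t$, so some circulant on $V\times V'$ agrees with $T$ on $Z\times Z'$.

Extend this circulant by zeros to an $s\times s$ matrix $C_{Z,Z'}$. Then
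$$C_{Z,Z'}=\Phi_V^{-1}\Lambda'\Phi_{V'},$$
where $\Phi_V$ acts as $\Phi$ on $V$ and as the identity elsewhere, and $\Lambda'$ is supported on a single diagonal.

Let $E_Z$ be the diagonal projection onto the coordinates in $Z$. We have
$$X=\sum_{Z,Z'}(DE_Z)\,C_{Z,Z'}\,(E_{Z'}D').$$
Since $|\mathbb F|\ge3$, every diagonal matrix is a sum of two invertible diagonal matrices. Hence $X$ is a sum of at most $16\rho^2$ matrices $G\Lambda'H$, where $G$ and $H$ are invertible of depth $O(\log s)$. The lemma follows from (1). ∎

A *monomial* matrix is a permutation matrix times an invertible diagonal matrix.

**Lemma 5.** *Let $s$ be a prime factor of $N$, let $\omega$ be a primitive $s$th root of unity, and let $F=(\omega^{jk})_{j,k\in[s]}$. There is a matrix $W$ of depth $O(\log s)$ such that $I_2\otimes F=QW$ with $Q$ monomial.*

*Proof.* Write $\binom a2=a(a-1)/2$ for every integer $a$. Then
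$$jk=\binom j2-\binom{j-k}2+\binom{k+1}2 .$$
Thus Lemma 4 applies to $F$. It also applies to $-F^{-1}=-s^{-1}(\omega^{-jk})_{j,k}$. Both matrices are symmetric, so
$$W=U(F)\;U(-F^{-1})^{\mathsf T}\;U(F)=\begin{pmatrix}0&F\\-F^{-1}&0\end{pmatrix}$$
has depth $O(\log s)$. Finally,
$$\begin{pmatrix}F&0\\0&F\end{pmatrix}=\begin{pmatrix}0&-F^2\\I&0\end{pmatrix}W,$$
and $F^2$ is $s$ times the permutation $j\mapsto-j\bmod s$. ∎

**Theorem 3.** *The Fourier transform of length $N$, and its inverse, can be computed on zero-padded vectors of length at most $2N$ by $O(1)$ permutations, $O(\log N)$ plain stages and $O(\log S)$ diagonal matrices. The computation has two rounds. In each round the vector length is a multiple of $R=\lceil\log N\rceil$, and all but $O(1)$ of the diagonals consist of $R$ equal segments.*

*Proof.* Let $N=s_1\cdots s_k$. The transform goes through the following phases.

**Phase 0:** Separating the axes. Write an input index as $j=\sum_i(N/s_i)j_i\bmod N$, with $j_i\in[s_i]$. Represent an output index $h$ by its residues $h_i=h\bmod s_i$. Then
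$$\zeta^{jh}=\prod_i(\zeta^{N/s_i})^{j_ih_i}.$$
Up to a permutation on each side, the transform is therefore $F_1\otimes\cdots\otimes F_k$, where $F_i$ is a transform of length $s_i$.

Split the axes into groups of sizes $\lceil k/2\rceil$ and $\lfloor k/2\rfloor$. A round applies the transforms of one group and leaves the other group idle. We describe a round whose active axes are numbered $1,\dots,d$.

**Phase 1:** Borrowing bits. Regard the idle axes as a single index with range $[N']$. The primes are distinct, so $N'\ge(\lfloor k/2\rfloor+1)!$. Admissibility gives $k\ge\sqrt{\log N}$, hence $R\le k^2+1$. It follows that $N'\ge2^dR$ for large $N$.

Extend the idle range with zero entries to the next multiple $uR2^d$ of $R2^d$. This at most doubles the length. Write an idle index as $(v,e_1,\dots,e_d)$, with $v\in[uR]$ and $e_i\in\{0,1\}$.

**Phase 2:** Interleaving. Permute the entries into lexicographic order of
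$$(v,\ e_1,j_1,\ e_2,j_2,\ \dots,\ e_d,j_d).$$
The map to be applied is now $I_{uR}\otimes(I_2\otimes F_1)\otimes\cdots\otimes(I_2\otimes F_d)$.

**Phase 3:** Running in lockstep. Write $I_2\otimes F_i=Q_iW_i$ by Lemma 5, and apply $I_{uR}\otimes W_1\otimes\cdots\otimes W_d$ by Lemma 3. This takes $\sum_iO(\log s_i)=O(\log N)$ plain stages and $O(\log S)$ diagonals. Each diagonal has the factor $I_{uR}$ on the left, so it consists of $R$ equal segments.

**Phase 4:** Returning the bits. Apply the monomial matrix $I_{uR}\otimes Q_1\otimes\cdots\otimes Q_d$, using one diagonal and one permutation. Then undo Phase 2 and drop the padding.

The two rounds together apply $F_1\otimes\cdots\otimes F_k$. For the inverse, replace $\zeta$ by $\zeta^{-1}$ and scale by $1/N$. ∎

**Corollary 1.** *Let elements of $\mathbb F$ be stored in $b$ bits, with 0 stored as all zeros. Suppose that, on $b$-bit registers, addition in $\mathbb F$ takes $O(1)$ steps and multiplication takes $\mu$ steps. Then a cyclic convolution of length $N$ takes $O(\log N+\mu\log S)$ steps on registers of $O(Nb)$ bits.*

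*Proof.* A convolution is three transforms and one pointwise product. Store a vector in consecutive $b$-bit fields. By Lemma 1(b), a plain stage is a shift, a mask and $O(1)$ further steps. A diagonal or a pointwise product takes $O(\mu)$ steps. By Lemma 2, a permutation takes $O(\log N)$ steps. ∎

## 4 Multipliers

We prove Theorem 1 in stages. We begin with a slow integer multiplier, and we ignore the number of constants until Section 4.4. We may assume that $w$ is large.

### 4.1 Construction of a slow multiplier

Let $\mathsf M(w)$ be the least number of steps that computes the $2w$-bit integer product on $w$-bit registers. The schoolbook method gives $\mathsf M(w)=O(w)$.

**Lemma 6.** *There is a $b=O(\log^2w)$ such that $\mathsf M(w)=O(\log w+\mathsf M(b)\log\log w)$.*

*Proof.* Let $N$ be the largest product of initial primes $2\cdot3\cdot5\cdots$ that is at most $w/\log w$. By Chebyshev's estimates, these primes and the next one are at most some $S=O(\log w)$. Hence $N>w/(S\log w)$. Put $\beta=\lceil2w/N\rceil$, so that $\log w\le\beta=O(\log^2w)$.

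Each input has at most $\lceil N/2\rceil$ digits of $\beta$ bits. The convolution of the two digit sequences therefore has at most $N$ terms, each smaller than $2^{3\beta}$.

Linnik's theorem [17] states that the least prime congruent to 1 modulo $a$ is at most $a^{O(1)}$. Take $a=N2^{3\beta}$ and let $P$ be this prime. Then $(\mathbb F_P,N,S)$ is admissible with $\rho=2$, and the cyclic convolution modulo $P$ equals the integer convolution. Choose a multiple $b=O(\beta)$ of $\beta$ with $P<2^{b-1}$. Note that $Nb=O(w)$.

Addition modulo $P$ is an addition followed by a conditional subtraction. The latter takes $O(1)$ steps, by turning a sign bit into a mask. For multiplication we use Barrett's reduction [2]. If $x<P^2$ and $v=\lfloor2^{2b}/P\rfloor$, then
$$0\le x-P\lfloor xv/2^{2b}\rfloor<2P.$$
Thus $\mu=O(\mathsf M(b))$.

The multiplier has three parts.

1. A selection moves the digits of each input into separate $b$-bit fields.
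2. Corollary 1 computes their convolution.
3. For each $e<b/\beta$, a selection gathers the $e$th digit of every field into consecutive blocks. We shift the result by $e\beta$ bits, and add these $O(1)$ numbers.

All registers have $O(w)$ bits, so Lemma 1(a) completes the proof. ∎

Using the schoolbook method for $\mathsf M(b)$ gives the slow bound $\mathsf M(w)=O(\log^2w\log\log w)$.

### 4.2 Improving the running time

Apply Lemma 6 again, this time with the slow multiplier inside the fields. Now $\mathsf M(b)=O((\log\log w)^3)$, and so
$$\mathsf M(w)=O\big(\log w+(\log\log w)^4\big)=O(\log w).$$

### 4.3 Carry-less products

Here we need a field of given characteristic that has many roots of unity and small degree. We use the theorem of Adleman, Pomerance and Rumely [1, Theorem 3]: for all large $X$ there is a positive integer $\lambda\le(\log X)^{O(\log\log\log X)}$ such that the product of the primes $s$ with $s-1\mid\lambda$ exceeds $X$.

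**Lemma 7.** *For every prime $p$, and every $n$ above an absolute constant, there are $N$, $S$ and an even $K\ge S$ such that $(\mathbb F_{p^K},N,S)$ is admissible and*
$$4n\le NK\le5n,\qquad K\ge2\log^2n,\qquad\log K=O((\log\log n)^2).$$

*Proof.* Take $\lambda$ for $X=n^2$, and put $S=\lambda+1$. List the primes $s\ne p$ with $s-1\mid\lambda$. Their product exceeds $n^2/S\ge n$. Choose $\rho\in\{2,3\}$ different from $p$, and let $t$ be the largest power of $\rho$ not exceeding $S$. Put
$$K_0=2\lambda t\lceil\log n\rceil^2 .$$
By Euler's theorem, if $K_0\mid K$ then $p^K-1$ is divisible by $t$ and by every listed prime.

Let $N$ be the largest product of an initial part of the list that is at most $n/K_0$. Then $N>n/(K_0S)$. Let $K$ be the least multiple of $K_0$ with $NK\ge4n$. Then $NK\le4n+NK_0\le5n$, and so $K<5K_0S$. This gives the bound on $\log K$, and also $\log S\le\sqrt{\log N}$. ∎

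Write $\mathbb F_{p^K}=\mathbb F_p[y]/(f)$. Cut two polynomials of degree less than $n$ into digits of $K/2$ coefficients, and regard each digit as a polynomial in $y$. Each input has at most $\lceil N/2\rceil$ digits, and a product of two digits has degree less than $K$. Hence one cyclic convolution of length $N$ over $\mathbb F_{p^K}$ gives the exact convolution of the digit sequences. Adding its overlapping terms gives the product.

Multiplication in $\mathbb F_{p^K}$ takes three polynomial products of length $O(K)$. Indeed, if $\deg x<2K$ and $v=\lfloor y^{2K}/f\rfloor$, then $\lfloor x/f\rfloor=\lfloor xv/y^{2K}\rfloor$, where the floor denotes the polynomial quotient.

Now take $p=2$, $n=w$, $b=K$ and $\beta=K/2$. Addition is XOR. To multiply two binary polynomials of length $O(K)$, spread their bits $\Theta(\log K)$ positions apart, far enough that no coefficient sum overflows. Multiply the resulting integers, and select the lowest bit of each coefficient.

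By Lemma 2 and Section 4.2, this takes $O(\log K)$ steps on registers of $O(K\log K)$ bits. By Lemma 1(a), $\mu=O(\log^2K)$ on $K$-bit registers. Corollary 1 then gives the convolution in
$$O(\log w+\log^3K)=O(\log w)$$
steps on registers of $O(w)$ bits. The digits are spread and recombined by $O(1)$ selections, as in Lemma 6, with XOR in place of addition.

### 4.4 Packing the constants

In both multipliers $\beta\ge\log w$, every field is a union of $\beta$-bit blocks, and $\mu$ and $\log S$ are $(\log\log w)^{O(1)}$. The constants are of three kinds.

**Block masks:** The plain stages, permutations and selections use $O(\log w)$ block masks. By Lemma 2(b) these fit in $O(1)$ registers, and each is recovered in $O(1)$ steps.

**Periodic constants:** These are the diagonals of Phase 3 and the repeated patterns used by pointwise multiplication. We perform every pointwise product at the padded length of one of the rounds, so each of these constants consists of $R$ equal segments. There are $O(\log S+\mu)$ of them, which is less than $R$.

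For each round, store one segment of each constant, side by side in a single register. To recover a constant, isolate its segment by two shifts and double it $\lceil\log R\rceil$ times by shifts and ORs. Over the whole program this costs $O(\mu\log S\log R)=o(\log w)$ steps.

**The rest:** Fieldwise addition and the remaining diagonals use $O(1)$ constants, which we store as they are.

Altogether there are $O(1)$ constants of $O(w)$ bits. This proves the upper bounds of Theorem 1.

### 4.5 Optimality

Brodnik, Miltersen and Munro [6, Theorem 17] prove that reversing $k\ge\log^{10}w$ bits takes $\Omega(\log k)$ steps. We reverse $k=\lfloor\sqrt w/2\rfloor$ bits with two products in which no carry occurs, so the argument covers both kinds of multiplication.

Multiply the $k$-bit input by $\sum_{j<k}2^{jk}$, and mask so that input bit $i$ remains only at position $i(k+1)$. Multiply the result by $\sum_{j<k}2^{(k-1-j)(k+2)}$. The term $(i,j)$ lands at position
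$$(k-1)(k+2)+(i-j)(k+2)-i.$$
These positions are distinct and less than $w$. The terms with $i=j$ occupy $k$ consecutive positions in reverse order, and a shift and a mask extract them. This completes the proof of Theorem 1. ∎

## 5 Polynomials over Finite Fields

We now prove Theorem 2. We use the $O(m\log m)$ time algorithm for $m$-bit integer multiplication [13], and the standard reduction of division to multiplication. Assume first that $q=p$, and let $\varepsilon>0$ be a small absolute constant.

**Large characteristic:** Suppose that $p>n^\varepsilon$, or that $n$ is bounded. Pack the coefficients into integers, allowing $O(\log(np))=O(\log p)$ bits for each. One integer product, followed by reducing the coefficients modulo $p$, gives the required bound.

Otherwise, take $N$, $S$ and $K$ from Lemma 7, and reduce to one convolution over $\mathbb F=\mathbb F_{p^K}$ as in Section 4.3. An element takes $b=K\lceil\log p\rceil$ bits, and $Nb=O(n\log p)$. It suffices to run the network of Theorem 3 in time $O(Nb\log N)$.

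**Preprocessing:** We find $\lambda$ by trial. An irreducible polynomial of degree $K$ can be found deterministically in time $(pK)^{O(1)}$ by Shoup's algorithm [21]. Berlekamp's algorithm [4] finds the roots of unity of the required orders, each at most $S\le K$, within the same bound. The product of primitive roots of orders $s_1,\dots,s_k$ serves as $\zeta$.

The proofs of Lemmas 4 and 5 are constructive and concern matrices of size at most $2S$. They therefore yield the factorizations of all the $W_i$ in time $(pK)^{O(1)}$. Since $K=n^{o(1)}$, preprocessing takes time $O(n)$ when $\varepsilon$ is small enough. Fetching the data for individual stages and diagonals also takes $O(n)$ time in total.

**Plain stages:** Copy the vector to a second tape, displace that head by the offset of the stage, and add in one scan. The mask of $I\otimes B\otimes I$ is obtained from that of $B$ by repeating each bit and then repeating the whole pattern. Counters generate it in time $O(N\log N)$. Addition in $\mathbb F$ takes linear time and $b\ge\log N$, so a stage takes time $O(Nb)$.

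**Diagonals:** Packing into integers multiplies two elements of $\mathbb F$ in time $O(b\log^2b)$. Each diagonal is a tensor product of short diagonals, which we build one axis at a time. The length at least doubles with each axis, so building and applying it takes $O(N)$ multiplications. As $\log b=O((\log\log n)^2)$, all the diagonals and the pointwise product take time
$$O(Nb\log^2b\,\log S)=o(Nb\log N).$$

**Permutations:** The destination of an entry is computed from its index by $O(\log N)$ arithmetic operations on $O(\log N)$-bit numbers. This takes time $O(\log^3N)=O(b\log N)$. We attach the destinations to the entries and merge sort, in time $O(Nb\log N)$.

There are $O(\log N)$ plain stages and $O(1)$ permutations. The total time is $O(Nb\log N)=O(n\log p\log n)$.

**Extension fields:** Let $q=p^r$. Lift the coefficients to polynomials in $y$ of degree less than $r$, and substitute $x=y^{2r}$. This gives one product of length $2rn$ over $\mathbb F_p$.

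It remains to reduce fewer than $2n$ coefficients modulo the defining polynomial. After one Newton inversion, each reduction takes $O(1)$ products of length $O(r)$ over $\mathbb F_p$. By the prime case, the total time is $O(n\log q\log(n\log q))$. ∎

## 6 Open Issues

1. Can two words be divided in $O(\log w)$ steps? Newton's iteration with our multiplier takes $O(\log^2w)$.
2. Lemma 7 depends on positive characteristic. Can polynomials over an arbitrary ring be multiplied in $O(n\log n)$ ring operations, improving on [7]?
3. Our programs are optimal in the number of word operations, but the resulting circuits need not be optimal. Does the saving of [19] extend to polynomials over $\mathbb F_2$?
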